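\documentclass{amsart}
\usepackage{amssymb, latexsym}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calZ}{{\mathcal Z}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Absence of phase transitions in log-gases]{Absence of phase transitions in one-dimensional log-gases\\with short-range forces of any strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

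The purpose of this paper is to show that the one-dimensional log-gas has no phase transition, even when a short-range force of
any strength is added to the logarithmic repulsion. By this we mean that the free energy and the local statistics are real
analytic at every temperature. Earlier results in this direction concern the purely logarithmic gas and rest on its matrix
model or on the convexity of its energy. Neither is available here.

We first describe the models. Place $n$ particles on the circle $\R/n\Z$ and let $v\in C^2_c(\R)$ be an even pair potential.
We write $\E_n^\beta$ for expectation with respect to the probability density proportional to
\begin{equation}\label{E:model}
\prod_{j<k}\bigl|e^{2\pi i x_j/n}-e^{2\pi i x_k/n}\bigr|^\beta\,e^{-\beta v(x_j-x_k)} .
\end{equation}
When $v=0$ this is Dyson's circular ensemble, \cite{Dyson}, seen at the microscopic scale; its limit is the
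$\mathrm{Sine}_\beta$ process of \cite{KS,VV}. We ask only that $v$ be \emph{stable} in the usual sense: for some $C$, every $m$
points on the line obey $\sum_{j<k}v(x_j-x_k)\geq-Cm$. The force may be attractive at some distances, and it may favour clusters
or other periodic patterns as strongly as one pleases.

Here is the simplest form of our result.

\begin{theorem}\label{T:pair}
Let $v$ be stable and let $0\leq f\in C^2_c(\R)$. The free energy per particle of \eqref{E:model}, normalized as in
\eqref{E:Zn}, and the Laplace functional
$$
\E_n^\beta\Bigl\{\exp\Bigl(-\sum_j f(x_j)\Bigr)\Bigr\}
$$
converge as $n\to\infty$. Both limits are real analytic functions of $\beta\in(0,\infty)$.
\end{theorem}

This follows from Theorem~\ref{T:main} and Corollary~\ref{C:local}, which allow many-body interactions and give joint
analyticity in $\beta$ and in the coupling constants.

Killip and Ryckman, \cite{KR}, proved that for $v=0$ the microscopic autocorrelations of the characteristic polynomial are
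analytic in $\beta$. They took this as evidence that there is no phase transition, and pointed out that the proper test is
analyticity of the Laplace functionals. The case $v=0$ of Theorem~\ref{T:pair} answers their question. The general case shows
that the answer owes nothing to exact solvability.

Much has since been learned about $v=0$. Formulae valid for all $\beta$ were found for the pair correlation in \cite{QV} and for
all correlation functions in \cite{AN}. The closest result to ours is that of Li, Qu, Valk\'o, and Vir\'ag, \cite{LQVV}, who use
the stochastic differential equation for $\mathrm{Sine}_\beta$ to continue its pair correlation holomorphically to
$\operatorname{Re}\beta>0$. On the side of statistical mechanics, the free energy functional of \cite{LS} has a unique minimizer,
by displacement convexity, \cite{EHL}, and the DLR equations have a unique solution in natural classes, \cite{A:DLR,CL}. The
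leading term in the decay of the pair correlation does change form at $\beta=2$; see \cite{A:BKT}. By Theorem~\ref{T:pair}, no
singularity of the Laplace functionals accompanies this change.

For general one-dimensional systems, analyticity goes back to van Hove, \cite{vanHove}. Dobrushin extended it to potentials with,
roughly, a finite first moment; see \cite{Dobrushin,CO}. The logarithm is very far from this class. Even after screening, local
observables interact like $r^{-2}$, and at that rate of decay the Ising chain does have a phase transition, \cite{FS}. A proof
must therefore exploit the sign of the screened interaction.

Our argument has three steps. First we write the log-gas exactly as a Gaussian mixture of screened gases in a fluctuating
background, and pass to coordinates that move with this background. After the particles are integrated out, each Gaussian mode is
coupled, to leading order, to a wavelet coefficient of a \emph{bounded} function, the stress. Second, wavelet coefficients of a
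bounded function are square summable above most points. With Jensen's inequality, this lets us cut the system at a cost that does
not grow with the number of scales. It follows that at some large scale the stress is nearly constant. Third, all scales beyond
that one are handled by a single cluster expansion.

Several ingredients are borrowed. The picture of a Gaussian displacement field is Haldane's, \cite{Haldane}. Finite-range
decompositions of Gaussian fields are standard in renormalization, \cite{BGM}, as are changes of variables in the study of linear
statistics, \cite{Johansson,BLS}. Decimating a chain before expanding is the method of \cite{CO}. We do not obtain an explicit
complex domain, and our observables are smooth, so the pointwise statement of \cite{LQVV} is not contained in ours.

\section{Preliminaries}

\begin{definition}
A real function $u$ on finite subsets $\gamma\subset\R$ is \emph{local} if there are $R$ and $C$ with the following properties.
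The value $u(\gamma)$ depends only on $\gamma\cap[-R,R]$. Each function $u(\{x_1,\ldots,x_j\})$ is $C^2$ on $x_1<\cdots<x_j$. If
$m$ points lie in $[-R,R]$, then $|u|\leq Cm^2$ and the first and second derivatives are bounded by $Cm^C$. The associated energy
is $U(\gamma)=\int u(\gamma-x)\,dx$. We call $u$ \emph{stable} if $U(\gamma)\geq-C\,\#\gamma$ for all $\gamma$.
\end{definition}

Let $\varrho\in C_c^\infty$ have integral one. A pair potential corresponds to
$u=\frac12\sum_{x\neq x'}\varrho(x)v(x-x')$. A function $v\in C_c^2(\R^r)$ of $r$ consecutive spacings gives
\begin{equation}\label{E:spacing}
u=\sum_j\varrho(x_j)\,v(x_{j+1}-x_j,\ldots,x_{j+r}-x_{j+r-1}),
\end{equation}
which is stable whatever the sign of $v$.

On the circle we extend $\gamma$ periodically and integrate over one period to define $U$. The partition function is
\begin{equation}\label{E:Zn}
\calZ_n(\beta,u)=\frac{n^{-\beta n/2}}{n!}\int_{[0,n)^n}\prod_{j<k}\bigl|e^{2\pi i x_j/n}-e^{2\pi i x_k/n}\bigr|^\beta
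 e^{-U}\,dx ,
\end{equation}
and $\E_n^{\beta,u}$ is the corresponding expectation.

From now on we fix $\beta_0>0$ and local functions $u_0,\ldots,u_p$, with $u_0$ stable, and put $u=u_0+\sum\lambda_iu_i$.
Positive constants $c$ and $C$ may change from line to line. In Sections~\ref{S:rep} and~\ref{S:exp} they depend only on the $u_i$
and on a compact subset of $(0,\infty)$ containing $\beta_0$, unless a subscript says otherwise.

We need two general lemmas. In the first, intervals have integer endpoints. Given weights $w_I$, let $Z_I=Z_{ab}$ be the sum of
$\prod w_J$ over all partitions of $I=[a,b]$ into intervals $J$, and let $Z_{aa}=1$.

\begin{lemma}\label{L:renewal}
Suppose $w_I\geq0$, $C^{-|I|}\leq Z_I\leq C^{|I|}$, and $w_I\leq Ce^{-c|I|}Z_I$. There are $\varepsilon,c',C'>0$, depending only on
$c$ and $C$, so that for complex weights with $|\tilde w_I-w_I|<\varepsilon e^{-c|I|}Z_I$,
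$$
\tilde Z_I=\exp\sum_{J\subset I}F_J \qtq{with} |F_J|\leq C'e^{-c'|J|}.
$$
Here $F_J$ is a holomorphic function of the weights of subintervals of $J$, and is real when these are non-negative.
\end{lemma}

\begin{proof}
In a random partition of $[a,b]$, a given $I$ occurs with probability at most $w_I/Z_I$. So with probability at least $\frac12$ a
given integer $x$ lies in a part of bounded length. Splitting that part at $x$ costs a bounded factor. Hence
\begin{equation}\label{E:split}
Z_{ax}Z_{xb}\geq c_0Z_{ab}.
\end{equation}

Let $p_b(r)=Z_{0,b-r}w_{[b-r,b]}/Z_{0b}\leq Ce^{-cr}$. These are the jump probabilities of a decreasing Markov chain which, by
\eqref{E:split}, visits each lower site with probability at least $c_0$. Suppose $Y_{b'}=\sum_rp_{b'}(r)Y_{b'-r}$ for $b'>b$, and
put $d_b=\sup_re^{-cr/2}|Y_{b-r}-Y_b|$. The chain overshoots any level by more than $j$ with probability $O(e^{-cj})$. Thus
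$|Y_{b'}-Y_b|=O(d_b)$ for $b'\geq b$, and stopping the chain when it reaches $(-\infty,x]$ gives
$$
\operatorname*{osc}_{[x,\infty)}Y\leq(1-c_0)\operatorname*{osc}_{[x-j,\infty)}Y+O(e^{-cj/2}d_b)\qtq{for}x\geq b+j.
$$
Iterating, we find a fixed $m$ with $d_{b+m}\leq\frac14d_b$.

Now replace $w_{[b-r,b]}$ by $\tilde w_{[b-r,b]}$ in $p_b(r)$, which changes it by at most $\varepsilon e^{-cr}$. Let
$y=(Y_{b-r}/Y_b-1)_{r\geq1}$, with norm $d_b/|Y_b|$. Then $m$ steps of the recursion act by
$$
y\mapsto\frac{Ly+O(\varepsilon)}{1+l(y)+O(\varepsilon)},\qquad\|L\|\leq\tfrac14,\quad\|l\|=O(1),
$$
where the error terms are affine in $y$. For small $\varepsilon$ this map preserves a small ball and contracts it by a factor
$\frac12$. Both $\tilde Z_{0b}/Z_{0b}$ and $\tilde Z_{1b}/Z_{0b}$ (set to zero at $b=0$) solve the recursion for $b\geq2$. When
$\tilde w=w$ they are bounded above and below for $b\geq 1$ and have $d_b\to0$. So for small $\varepsilon$ both enter the ball in a
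bounded number of steps and never vanish. Their vectors $y$ then approach one another exponentially fast. This is the required
bound on
$$
F_{[0,b]}=\log\frac{\tilde Z_{0b}\,\tilde Z_{1,b-1}}{\tilde Z_{0,b-1}\,\tilde Z_{1b}},\qquad b\geq2 .
$$
Put $F_{[0,1]}=\log\tilde Z_{01}$ and treat other left endpoints likewise. The sum over $J\subset I$ telescopes.
\end{proof}

The second lemma is a cluster expansion for unbounded interactions.

\begin{lemma}\label{L:cluster}
Let $\omega_v$ be finitely many independent random variables. Let $Y_v\geq0$ obey $\E e^{Y_v}\leq2$, and suppose the $Y_v$ can be
divided into five families, each consisting of independent variables. Let $\Phi_\alpha$ be complex functions of
$(\omega_v)_{v\in S_\alpha}$ with $|\Phi_\alpha|\leq\varepsilon_\alpha\max_{v\in S_\alpha}(1+Y_v)$. For each $a\in(0,1]$ there is
$\varepsilon(a)>0$ so that if
\begin{equation}\label{E:load}
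\sum_{\alpha:\,v\in S_\alpha}\varepsilon_\alpha e^{a|S_\alpha|}\leq\varepsilon(a)\qtq{for all}v,
\end{equation}
then $\E\exp\sum\Phi_\alpha$ is the exponential of its cluster series. The clusters containing a given $v$ have total absolute
weight at most one.
\end{lemma}

\begin{proof}
Expand $\prod(1+(e^{\Phi_\alpha}-1))$ and group the factors into families $\mathcal F$ that are connected through overlaps of the
$S_\alpha$. By independence, this gives a polymer model. Write $S$ for the union of the supports in $\mathcal F$, and
$\varepsilon=\varepsilon(a)$. We use $|e^\Phi-1|\leq|\Phi|e^{|\Phi|}$ and assign each $\alpha\in\mathcal F$ to a point of
$S_\alpha$ where the maximum is attained. If $m_v$ indices are assigned to $v$, H\"older's inequality bounds the contribution of
this assignment by
$$
\prod_{\alpha\in\mathcal F}\varepsilon_\alpha\cdot\E\prod_{v\in S}(1+Y_v)^{m_v}e^{\varepsilon(1+Y_v)}
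\leq e^{C\varepsilon|S|}\prod_{v\in S}m_v!\prod_{\alpha\in\mathcal F}C\varepsilon_\alpha .
$$
The factorials count orderings. Accordingly, let a \emph{bundle} be a point $v$ together with a list $\alpha_1,\ldots,\alpha_m$ of
indices whose supports contain $v$. Give it weight $\prod C\varepsilon_{\alpha_i}$ and support $\bigcup S_{\alpha_i}$. By
\eqref{E:load}, the sum of $(\text{weight})\cdot e^{a|\text{support}|/2}$ over bundles whose support contains a given point is at
most $C_a\sum_m m(C\varepsilon)^m$. Summing over spanning trees, leaves first, we see that connected families of bundles covering
a given point have total weight $O_a(\varepsilon)$, even with an extra factor $e^{a|S|/4}$. Hence the polymer weights $\zeta(S)$ obey
$\sum_{S\ni v}|\zeta(S)|e^{a|S|/8}\leq a/8$. This is the condition of Koteck\'y and Preiss, \cite{KP}, and the conclusion is their
theorem.
\end{proof}

\section{The basic representation}\label{S:rep}

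Change the unit of length so that the density is an integer $\rho$ and each $u_i$ has $R\leq\frac1{16}$. The circle $\T$ now has
length $\ell=n/\rho$. We describe the particles by an integer-valued counting function $N$, which jumps by one at each of them.
We write $dN$ for Lebesgue measure on $n$-point sets times counting measure on the additive integer in $N$.

Choose non-negative $\psi\in C_c^\infty(-1,1)$ and $\chi\in C_c^\infty((-\frac14,\frac14)\times(1,2))$. Put
$\psi_1(x)=\iint\psi(\frac{x-a}b)\chi(a,b)\,da\,db/b$ and
$$
c_k(\xi)=3\int_{2^k}^{2^{k+2}}|\hat\psi(t\xi)|^2\,dt+s^2\int_{2^k}^{2^{k+1}}|\hat\psi_1(t\xi)|^2\,dt .
$$
By scaling, $\sum_{k\in\Z}c_k$ is a multiple of $1/|\xi|$. We normalize $\psi$ and $\chi$ so that
\begin{equation}\label{E:beta}
\rho^2\sum_{k\in\Z}c_k(\xi)=\frac1{\pi\beta|\xi|}\qtq{with}\frac1\beta=\frac1{\beta_0}+s^2 .
\end{equation}
Our small parameters are $z=(s,\lambda_1,\ldots,\lambda_p)$.

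Let $A=(\rho^2\sum_{k<0}c_k)^{-1}$. The sum is entire in $\xi$ and is positive on $\R$ for real $s$. So for small complex $s$, the
function $A$ is holomorphic in a strip around $\R$, where $A=\pm\pi\beta\xi+O(|\xi|^{-\infty})$ as
$\operatorname{Re}\xi\to\pm\infty$. Fix an even $0\leq\kappa\in C_c^\infty(-\frac1{16},\frac1{16})$ that equals one near zero. Then
$$
A(\xi)=\beta\int\kappa(r)\frac{1-\cos\xi r}{r^2}\,dr+a_0+\hat a(\xi),
$$
where $a_0$ is a constant and $a$ is smooth, with exponentially decaying derivatives. Both are holomorphic in $s$. If $f-N$ is
$C^1$, we define
\begin{equation}\label{E:H}
\begin{aligned}
\calH(f)={}&\frac\beta4\iint\kappa(x-x')\frac{(f(x)-f(x'))^2-|N(x)-N(x')|}{(x-x')^2}\,dx\,dx'\\
&+\frac{a_0}2\int f^2\,dx+\frac12\iint a(x-x')f(x)f(x')\,dx\,dx' .
\end{aligned}
\end{equation}
For periodic $f$, the variable $x$ runs over one period and $x'$ over $\R$. Thus $\calH(f)$ is $\frac12\langle f,Af\rangle$ with
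the infinite self-energy of the jumps removed.

\begin{lemma}\label{L:mixture}
Let $z$ be small and real. Let $\phi$ be a stationary centred Gaussian field on $\T$ with spectral density $\sum_{k\geq0}c_k$ at
non-zero frequencies. Then
$$
\calZ_n(\beta,u)=e^{np_0(s)+o(n)}\,\E\int e^{-\calH(N-\rho x-\rho\phi)-U}\,dN,
$$
where $p_0$ is holomorphic for $|s|<c$.
\end{lemma}

\begin{proof}
Let $h=N-\rho x+b$ with $b\in[0,1)$. Let $\calH_0(h)$ be the form with symbol $\pi\beta|\xi|$ in place of $A$, and with the same
subtraction. Up to a constant, $h$ is a sum of $n$ sawtooth functions. By Parseval, the cross terms in $\calH_0(h)$ give
$-\beta\sum_{j<k}\log|2\sin\frac{\pi}\ell(x_j-x_k)|$. By scaling, each diagonal term gives $\beta(\frac12\log\ell+\text{const})$.
Next,
$$
\calH(h-\rho\phi)-\calH_0(h)=\tfrac12\langle h,(A-\pi\beta|\xi|)h\rangle-\rho\langle h,A\phi\rangle
 +\tfrac12\rho^2\langle\phi,A\phi\rangle .
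$$
Exponentiate the negative of this and average over $\phi$. By \eqref{E:beta}, each frequency $\xi\neq0$ contributes
$(\pi\beta|\xi|/A(\xi))^{1/2}$, whatever $h$ may be. Summing over the integer in $N$ and integrating over $b$, the zero frequency
contributes $(2\pi/\ell A(0))^{1/2}$. The logarithm of the product is a Riemann sum for an integral that is holomorphic in $s$.
Lastly, translation by $b/\rho$ shows that the integral over $N$ and $\phi$ does not depend on $b$.
\end{proof}

We will use $y=x+\phi(x)$ as a coordinate. For this to be useful, the small scales of $\phi$ must be carried along by the large
ones. So we build $\phi$ from the top down, on a moving grid.

A \emph{cell of level} $k\geq0$ is an interval $Q=[j2^k,(j+1)2^k]$ of the $y$ axis. Let $Q^+$ be the union of $Q$ and its two
neighbours. The \emph{shadow} $Q^*$ is the set of points within $C_02^k$ of $Q$, where $C_0$ is a large constant. To $Q$ we attach
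a pair $G_Q=(W,W')$ of independent white noises on the unit square. We regard it as an element of the dual of $H^2\times H^2$, with
norm $\|\cdot\|$, and call its law $\Gamma$. Put $g_Q=2^{-k}G_Q$. We say $G_Q$ is \emph{small} if
$$
\|g_Q\|\leq\theta_k:=\theta2^{-k/4},
$$
where $\theta$ is a small constant. Let $\Gamma_k$ be $\Gamma$ conditioned on this event. These laws are all symmetric and have
$\E e^{c\|G\|^2}\leq C$. Consequently
\begin{equation}\label{E:subG}
\E\,e^{\Lambda(G)}\leq e^{C\|\Lambda\|^2}\qtq{for every real linear functional}\Lambda .
\end{equation}

Suppose we are given an increasing map $X_{k+1}$ from the $y$ axis to the $x$ axis, with $\frac12\leq X_{k+1}'\leq2$. Using affine
maps, regard $W$ as a white noise on $X_{k+1}(Q^+)\times[2^k,2^{k+2}]$ and $W'$ as one on $X_{k+1}(Q)\times[2^k,2^{k+1}]$. Define
\begin{gather*}
\phi_Q(x)=\iint\psi\bigl(\tfrac{x-x'}t\bigr)\frac{W(dx',dt)}t,\qquad
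W^\sharp(x,t)=\iint\chi\bigl(\tfrac{x-x'}{t'},\tfrac t{t'}\bigr)\frac{W'(dx',dt')}{t'^2},\\
D_Q=\exp\bigl\{s\langle W,W^\sharp\rangle-\tfrac12s^2\|W^\sharp\|_{L^2}^2\bigr\}.
\end{gather*}
Note that $W^\sharp$ is supported in the domain of $W$ and that $|\log D_Q|\leq C|s|\,\|G_Q\|^2$. For real $s$, the measure
$D_Q\,d\Gamma$ is the law of $(W+sW^\sharp,W')$. The intervals $X_{k+1}(Q^+)$ cover the line three times and the intervals
$X_{k+1}(Q)$ cover it once. Therefore, under these measures, the sum of $\phi_Q$ over level $k$ is a stationary Gaussian field with
spectral density $c_k$, \emph{whatever $X_{k+1}$ may be}.

Starting from some $X_m$ and from small variables $G_Q$, we define $X_{m-1},\ldots,X_0$ by
\begin{equation}\label{E:grid}
X_k^{-1}=X_{k+1}^{-1}+\sum_{Q\text{ of level }k}\phi_Q .
\end{equation}
A \emph{regular family} is one in which the data depend on $\sigma=(\sigma_1,\sigma_2)$ as follows. The function $\log X_m'$ is
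bounded in $C^2$, in the variables $(2^{-m}y,\sigma)$. The $g_Q$ are affine in $\sigma$ with $\|\partial_\sigma g_Q\|\leq1$, and they
are constant on all but at most two levels.

\begin{lemma}\label{L:grid}
If $|\log X_m'|\leq\frac1{10}$, then \eqref{E:grid} defines maps with $\frac12\leq X_k'\leq2$. Along a regular family, $\log X_k'$ and
$2^{-k}(X_k-X_{k+1})$ are bounded in $C^2$ as functions of $(2^{-k}y,\sigma)$, uniformly in $k$ and $m$. Within $20\cdot2^k$ of a
point $y$, they depend only on those $G_Q$ with $y\in Q^*$ and on the values of $X_m'$ within $C_02^m$ of $y$.
\end{lemma}

\begin{proof}
Use $2^k$ as the unit of length. Let $\eta=\sum\phi_Q\circ X_{k+1}$ and $S=(\mathrm{id}+\eta)^{-1}$. Then
$$
X_k=X_{k+1}\circ S\qtq{and}\log X_k'=\bigl(\log X_{k+1}'-\log(1+\eta')\bigr)\circ S .
$$
Now $\eta(y)$ is linear in boundedly many $g_Q$. Its coefficients are fixed smooth functions of increments of $X_{k+1}$ between
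points at bounded distance from $y$. Summing these distances over the levels proves the last claim, for $C_0$ large. Also
$|\eta|+|\eta'|\leq C\theta_k$, which proves the first claim, for $\theta$ small.

Take the derivatives of $\log X_k'$ in the order $\partial_y,\partial_\sigma,\partial_y^2,\partial_y\partial_\sigma,\partial_\sigma^2$.
By the chain rule, the supremum $V_k$ of each obeys
$$
V_k\leq(1+C\varepsilon_k)V_{k+1}+C\varepsilon_k,
$$
where $C$ depends on the bounds for the earlier ones. Here $\varepsilon_k=1$ on the levels that move and $\varepsilon_k=\theta_k$
otherwise. (Halving the unit of length only decreases $y$ derivatives.) As $\sum\varepsilon_k\leq C$, the $V_k$ are bounded. The
bounds on $X_k-X_{k+1}=X_{k+1}\circ S-X_{k+1}$ follow.
\end{proof}

On the circle we use cells of levels $k<K$, where $2^K$ is comparable to $\ell/(100C_0)$. The last cell of each level is lengthened,
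by a factor less than two, so that the cells fit; this affects no estimate. The remaining part of $\phi$, with spectral density
$\sum_{k\geq K}c_k$ and no zero mode, is treated as one further variable $\phi_{\rm top}$ of level $K$. It has norm
$\sum_{i\leq3}\ell^i\|\phi_{\rm top}^{(i)}\|_\infty$, shadow $\T$, and $D=1$. We start from $X_K^{-1}=x+\phi_{\rm top}$ and write
$X=X_0$.

It remains to allow for variables that are not small. We always draw $G_Q$ from $\Gamma_k$, and always build the grid from these. In
addition, $Q$ may carry a \emph{mark} $\hat G_Q$, which is not small and which replaces $G_Q$ in $\phi$. An unmarked cell has weight
one, and a mark has weight
$$
\frac{D_Q(\hat G_Q)}{D_Q(G_Q)}\,\frac{\Gamma(d\hat G_Q)}{\Gamma(\text{small})}.
$$
Conditioning level by level from the top, we see that with these weights and the factors $D_Q(G_Q)$, the field $\phi$ has the right
law, up to the normalization $\prod\Gamma(\text{small})$. Moreover
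$$
f:=N-\rho x-\rho\phi=N-\rho X^{-1}-\rho e,\qquad e=\sum_{\text{marks}}\bigl(\phi_Q(\hat G_Q)-\phi_Q(G_Q)\bigr).
$$
Let $Z_\T$ be the integral of $e^{-\calH(f)-U}$ over $N$ and the marks. After adding a constant to $p_0$, Lemma~\ref{L:mixture} reads
\begin{equation}\label{E:rep}
\calZ_n(\beta,u)=e^{np_0(s)+o(n)}\,\E\Bigl\{Z_\T\prod_QD_Q(G_Q)\Bigr\},
\end{equation}
where the $G_Q$ are independent with laws $\Gamma_k$.

Our next task is to show that $\log Z_\T$ is a sum of local terms. Substitute $x=X(y)$ everywhere, including in the particle
positions, and write $N$, $f$, $e$ also for their compositions with $X$. The last term of \eqref{E:H} becomes
$\iint_{y<y'}\tilde a(y,y')f(y)f(y')$. Choose $\varpi(r)=Ce^{-c|r|}$ so that $\varpi(y-y')$ dominates $\tilde a$ and its first two
derivatives along regular families. Put
$$
J(y,y')=\varpi(y-y')\bigl(1+f(y)^2+f(y')^2\bigr)-\tilde a(y,y')f(y)f(y').
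$$
For real $z$, this is comparable to its first term. Then
$$
\exp\Bigl\{-\iint_{y<y'}\tilde aff\Bigr\}=\exp\Bigl\{-\|\varpi\|_{L^1}\int(\tfrac12+f^2)\Bigr\}
 \sum_{j\geq0}\frac1{j!}\Bigl(\iint_{y<y'}J\Bigr)^j .
$$
We read the series as a sum over finite sets of \emph{bonds} $[y,y']$. A \emph{configuration} consists of $N$, the marks, and the bonds.

An integer $b$ is a \emph{cut} if $N=\rho b$ on $[b-\frac14,b+\frac14]$ and $b$ lies in no bond and in no shadow of a marked cell.
Assign each of the remaining integrals in $\calH$ and $U$ according to the position of its first variable. Then the weight of a
configuration factors at cuts. For an interval $I$, let $Z_I$ be the total weight of configurations on $I$ with cuts at both ends.
Let $w_I$ be the weight of those with no other cut. These are related as in Lemma~\ref{L:renewal}. The \emph{size} of a
configuration on $I$ is
$$
E=|I|+\int_If^2+\sum_{\text{marks}}\|\hat G_Q\|^2+\#\{\text{bonds}\}+\sum_{0<y_j-y_i<1}\bigl(1-\log(y_j-y_i)\bigr).
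$$

\begin{lemma}\label{L:pieces}
For small real $z$ we have $C^{-|I|}\leq Z_I\leq C^{|I|}$. There is $\delta>0$ so that under the probability measure defined by $Z_I$,
$$
\E\bigl\{e^{\delta E};\ \text{there is no interior cut}\bigr\}\leq Ce^{-c|I|}.
$$
The same holds with $\T$ in place of $I$. The constants do not depend on the $G_Q$.
\end{lemma}

\begin{proof}
Configurations with a cut at every integer give $Z_I\geq C^{-|I|}$.

For the upper bound, sum over the bonds and return to the variable $x$. On an interval, taper $f$ to zero just outside; the error is
$O(1+\|f\|_{L^2})$ and will be absorbed. Let $n_j$ be the number of particles in $[j,j+1]$, and let $e_j$ be the maximum of $|e'|$ on
$[j-1,j+2]$. A mark of level $k$ contributes $O(2^{-k}\|\hat G_Q\|)$ to $O(2^k)$ of the $e_j$. Using this, and comparing $f$ on
either side of $[j,j+1]$, we find
\begin{equation}\label{E:nj}
\sum e_j^2\leq C\sum\|\hat G_Q\|^2\qtq{and}\sum n_j^2\leq C\Bigl(|I|+\|f\|_{L^2}^2+\sum e_j^2\Bigr).
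\end{equation}
Split the first integral in \eqref{E:H} at $|x-x'|=\eta$, with $\eta$ small. If $\nu$ particles lie between $x$ and $x'$, the
numerator is at least $\nu(\nu-1)-C\nu(1+e_j)|x-x'|$. So the near part is at least
$$
\beta\sum_{i<j}\log_+\frac\eta{|x_i-x_j|}-\beta\,\#\{i<j:|x_i-x_j|<\eta\}-C\eta\sum n_j(1+e_j).
$$
It is also at least the last term alone. The rest of $\calH$ is $O_\eta(|I|)$ plus the quadratic form with symbol
$$
\bigl(A(\xi)-\pi\beta|\xi|\bigr)+\beta\int_{|r|>\eta}\frac{1-\cos\xi r}{r^2}\,dr .
$$
This symbol is at least $c$, uniformly in $\eta$. Indeed, both terms are non-negative, the first is positive at $\xi=0$, and the
second is bounded below away from $\xi=0$. By stability, $U\geq-C|I|-C|z|\sum n_j^2$. Take $\eta$ times our first bound on the near
part plus $1-\eta$ times the second, and use \eqref{E:nj}. For $\eta$ and $z$ small,
$$
\calH+U\geq c\|f\|_{L^2}^2+\eta\beta\sum_{i<j}\log_+\frac\eta{|x_i-x_j|}-C(\eta+|z|)\sum\|\hat G_Q\|^2-C_\eta|I| .
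$$
Fix $\eta$ so small that the Gaussian tails of the marks absorb the third term. There are $O(|I|)$ cells to mark, and the particle
positions have total volume at most $C^{|I|}$. On $\T$, the first term controls the sum over the integer in $N$. Given $N$ and the
marks, the bonds form a Poisson process of intensity $J$. Thus the integral of $e^{\delta E}$ over all configurations is at most
$C^{|I|}$, for small $\delta$. In particular $Z_I\leq C^{|I|}$. By H\"older's inequality, after decreasing $\delta$, it remains
to show that the probability of having no cut is exponentially small.

For some constant $M$, we have $E\leq M|I|$ except with exponentially small probability. Let $r$ be an integer, large in terms of $M$.
Call a bond or a shadow \emph{long} if its length exceeds $r/4$. Let $L$ be the total length of the long bonds. Given $N$ and the
marks, $\E e^{cL}\leq\exp\{Ce^{-cr}(|I|+\|f\|_{L^2}^2)\}$. So we may also assume $L\leq|I|/1000$.

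Tile $I$, up to a bounded remainder, by intervals $[b-r,b+r]$ with $b\in\Z$. Call $[b-\frac r2,b+\frac r2]$ the \emph{window} of the
tile. Put $M'=CMr$. A tile is \emph{good} if
\begin{itemize}
\item[(a)] it meets no long bond and no long shadow of a mark;
\item[(b)] it contains at most $M'$ particles, it meets at most $M'$ bonds not contained in its window, and all marks whose shadows
meet it have $\|\hat G_Q\|^2\leq M'$;
\item[(c)] $N(b-\frac r2)\leq\rho b\leq N(b+\frac r2)$.
\end{itemize}
At least half of the tiles are good. Indeed, marks of level $k$ have $\|\hat G_Q\|^2\geq\theta^22^{3k/2}$, so long shadows meet a
fraction $O(Mr^{-1/2})$ of the tiles. Long bonds meet at most a tenth of them. By Markov's inequality, on nine tenths of the tiles
the number of particles, the number of short bonds, $\int f^2$, and $\sum\|\hat G_Q\|^2$ over short shadows are all at most $M'$. Such
a tile obeys (b) if it obeys (a), and it then has $|e|\leq C(M'\log r)^{1/2}\ll r$. If (c) failed, monotonicity of $N$ would force
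$\int f^2\geq cr^3>M'$.

Now condition on everything except three things: the positions of the particles inside windows, the bonds inside windows, and the
marks that have $\|\hat G_Q\|^2\leq M'$ and shadow inside a window. This determines which tiles are good, and the good windows are
conditionally independent. In each of them $f$ is bounded, so the total conditional weight is bounded above. By (c) we can create a
cut at $b$: use no bonds or marks, and place the particles, well separated, in the right numbers on the two sides of $b$. Such
configurations have weight bounded below. So each good tile has a cut with conditional probability at least $c(r,M)>0$.
\end{proof}

We write $g=(g_Q)$ for the whole collection of variables. We write $g_j$ or $g_{<j}$ for the result of setting to zero all those not of
level $j$, or not of level below $j$. On the line we start from $X_m=\mathrm{id}$ unless we say otherwise. Let $\phi^\circ[g_j]$ be the
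sum of $\phi_Q$ over level $j$, computed with $X_{j+1}=\mathrm{id}$. Let $\|g_j\|_I$ be the largest $\|g_Q\|$ on level $j$ with
$Q^*\cap I\neq\emptyset$.

\begin{proposition}\label{P:F}
There are functions $F_I(g,z)$, holomorphic for $|z|<c$ and real for real $z$, with the following properties.

{\rm(i)} $F_I$ depends only on those $g_Q$ with $Q^*\cap I\neq\emptyset$, and on $X_m'$ within $C_02^m$ of $I$. Along regular families,
$F_I$ and its first two derivatives are $O(e^{-c|I|})$. Similarly, $\log D_Q$ and its first two derivatives are $O(|s|\,\|G_Q\|^2)$ if
$G_Q$ is held fixed.

{\rm(ii)} Let $\tau_I(g)$ be the derivative of $F_I(g,0)$ at $\sigma=0$ when $X_m(y)=(1-\sigma)y$. Then
$|\tau_I(g)-\tau_I(g_{<i})|\leq C\theta_ie^{-c|I|}$. The derivative of $F_I(g,0)$ in a direction $\dot g_j$ on level $j$ is
\begin{equation}\label{E:stress}
\tau_I(g)\,\phi^\circ[\dot g_j]'(\min I)+O\bigl(2^{-j/8}e^{-c|I|}\|\dot g_j\|_I\bigr).
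\end{equation}

{\rm(iii)} On the line, with independent variables of laws $\Gamma_k$ on the levels $k<m$, let
$$
\Xi_{\ell,m}(z)=\E\exp\Bigl\{\sum_{I\subset[0,\ell]}F_I(g,z)+\sum_{Q\subset[0,\ell]}\log D_Q\Bigr\}.
$$
For small real $z$,
$$
\limsup_{n\to\infty}\tfrac1n\bigl|\log\calZ_n(\beta,u)-np_0(s)-\log\Xi_{n/\rho,m}(z)\bigr|\leq C2^{-m/4}.
$$
\end{proposition}

\begin{proof}
Fix a configuration in the $y$ coordinates. Since $\calH$ and $U$ are translation invariant, its weight involves the grid only through
$X'$ and differences of the maps $X_k$. Lemma~\ref{L:grid} controls these. The integrand in the first term of \eqref{E:H} is
$[(f(y)-f(y'))^2-|N(y)-N(y')|]/(y-y')^2$ times a bounded factor with bounded $\sigma$ derivatives, and its absolute value has integral
$O(E)$. A mark of level $k$ also involves $G_Q=2^kg_Q$ directly, but $2^k\leq|I|\leq E$. It follows that the first two $\sigma$
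derivatives of the logarithm of the weight are $O(E^C)$. It also follows that the weight at complex $z$ is at most $e^{C|z|E}$ times
the weight at $z=0$. By Lemma~\ref{L:pieces},
$$
|\partial_\sigma^\alpha w_I(z)|\leq Ce^{-c|I|}Z_I(0)\qtq{for}|\alpha|\leq2,\ |z|<c .
$$
By the Schwarz lemma, $|w_I(z)-w_I(0)|\leq C|z|e^{-c|I|}Z_I(0)$. Now apply Lemma~\ref{L:renewal}, taking as reference the weights at
$z=0$ and at the given $\sigma$. This defines $F_I$, and Cauchy's estimates and the chain rule bound its derivatives. The claim about
$D_Q$ is immediate from Lemma~\ref{L:grid}. This proves (i).

Set the levels $l\geq i$ to zero one at a time. By the bound on mixed derivatives, this changes any first derivative of $F_I$ by
$O(\sum_{l\geq i}\theta_le^{-c|I|})$. That proves the first claim in (ii). It also reduces \eqref{E:stress} to the case $g=g_{<i}$ with
$i=\lfloor j/2\rfloor$. In that case the variation is the same as varying the initial map $X_i=\mathrm{id}$ in the direction
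$-\phi^\circ[\dot g_j]$. Within $C_02^i$ of $I$, the function $\phi^\circ[\dot g_j]'$ differs from its value at $\min I$ by
$O((2^i+|I|)2^{-j}\|\dot g_j\|_I)$, in $C^2$ at scale $2^i$. The constant part gives the main term of \eqref{E:stress}, and (i) bounds the
rest.

For (iii), note that by Lemma~\ref{L:pieces} there is a cut on $\T$ with high probability. The proof of \eqref{E:split} then shows that
$0$ is a cut with probability at least $c$. Hence $\log Z_\T=\sum_{I\subset[0,\ell]}F_I+O(1)$. In \eqref{E:rep}, bound the factors $D_Q$
of level at least $m$ above and below by $\exp(\pm C|s|\,\|G_Q\|^2)$. In all other factors, set the variables of level at least $m$ to
zero. By (i), this changes the exponent by $O(\theta_m(\ell+\Sigma))$, where $\Sigma$ is the sum of $\|G_Q\|^2$ over levels below $m$. The
upper levels now integrate to $\exp O(2^{-m}\ell)$. The remaining exponent is $O(\ell+|s|\Sigma)$, so we may restrict to
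$\Sigma\leq C\ell$. Finally, for fixed $m$, passing from the circle to the line changes the exponent by a bounded amount.
\end{proof}

\section{The expansion}\label{S:exp}

The particles have now disappeared. In the next two lemmas $z=0$. Fix $k$, keep only the levels below $k$, and put
$$
H=\sum_{|I|\leq2^k}F_I(g_{<k},0)\qtq{and}\tau_k(x)=\sum_{|I|\leq2^k,\ \min I=\lfloor x\rfloor}\tau_I(g_{<k}).
$$
We call $\tau_k$ the \emph{stress}. It is bounded uniformly in $k$, $x$, and $g$. Write $\partial_Q$ for the derivative in $G_Q$. For
cells $Q$ and $Q'$ of levels $j$ and $j'$, Proposition~\ref{P:F} gives
\begin{gather}
\|\partial_QH\|\leq C,\qquad\|\partial_Q\partial_{Q'}H\|\leq C2^{-\max(j,j')},\label{E:dH}\\
\partial_QH[G]=\int\tau_k\,\phi_Q'\,dx+O(2^{-j/8}\|G\|),\label{E:dH stress}
\end{gather}
where $\phi_Q$ is computed from $G$ with $X_{j+1}=\mathrm{id}$. By the first bound, in any Gibbs measure with weight $e^H$, the
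conditional law of $G_Q$ has density at most $Ce^{C\|G_Q\|}$ with respect to $\Gamma_j$. So, whatever the boundary conditions,
\begin{equation}\label{E:moment}
\E\|G_Q\|^2\leq C .
\end{equation}

Divide the line into \emph{slabs} of length $C_12^k$, where $C_1\geq100C_0$ is a fixed power of two. The state of a slab is the list of
its variables. Each term of $H$ involves at most two adjacent slabs. Let $T$ be the transfer kernel: the exponential of the sum of those
terms with $\min I$ between the midpoints of two adjacent slabs. It is bounded above and below. So it has a leading eigenvalue, with
eigenfunctions that are bounded above and below, and these define a stationary Markov chain $\nu_k$ which is a Gibbs measure for $e^H$.

The next lemma is the heart of the matter.

\begin{lemma}\label{L:mixing}
Under $\nu_k$, the joint law of two slabs at distance $r\geq4$ has density $1+O(e^{-cr})$ with respect to the product of their laws.
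The constants do not depend on $k$.
\end{lemma}

\begin{proof}
We will show that
\begin{equation}\label{E:cross}
T^4(\mathsf a,\mathsf b)\,T^4(\mathsf a',\mathsf b')\leq C\,T^4(\mathsf a,\mathsf b')\,T^4(\mathsf a',\mathsf b)
\end{equation}
for all states. By the theorem of Birkhoff and Hopf, \cite{Birkhoff,Hopf}, such a kernel contracts Hilbert's projective metric by a factor
that depends only on $C$. Hence all cross ratios of $T^r$ are $1+O(e^{-cr})$. The density in question has the same cross ratios and has
marginals equal to one, so the lemma follows.

Let $x$ be a point in the middle one of the five slabs, and let $\calC_x$ be the set of cells with $x\in Q^*$. It has $O(1)$ cells on each
level. Let $g^\circ$ be $g$ with the variables in $\calC_x$ set to zero. Define $T_x(\mathsf a,\mathsf b)$ in the same way as
$T^4(\mathsf a,\mathsf b)$, but with $g^\circ$ in place of $g$, and without the terms having $x\in I$. The omitted terms total $O(1)$.
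Each remaining term depends only on cells to the left of $x$ or only on cells to its right. So $T_x$ is a function of $\mathsf a$ times a
function of $\mathsf b$.

By \eqref{E:dH} and Taylor's theorem,
\begin{equation}\label{E:Taylor}
H(g)-H(g^\circ)=\sum_{Q\in\calC_x}\partial_QH(g^\circ)[G_Q]+O(R_x),\qquad R_x=\sum_{Q\in\calC_x}2^{-j/2}\|G_Q\|^2,
\end{equation}
where $j$ is the level of $Q$. In the measure that defines $T_x$, the variables in $\calC_x$ are symmetric and independent of $g^\circ$.
So the linear term has mean zero, and Jensen's inequality gives
\begin{equation}\label{E:lower}
T^4(\mathsf a,\mathsf b)\geq c\,T_x(\mathsf a,\mathsf b)\qtq{for \emph{every}}x .
\end{equation}

For the opposite bound, let $S_x(g)=\sum_{Q\in\calC_x}\|\partial_QH(g)\|^2$. By \eqref{E:dH}, $S_x(g^\circ)\leq2S_x(g)+CR_x$. Let $\E_0$
denote integration of the variables in $\calC_x$ against their laws $\Gamma_j$. Note that $\E_0e^{CR_x}=O(1)$, because the variables on
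low levels are bounded. So \eqref{E:Taylor}, \eqref{E:subG}, and Cauchy--Schwarz give
$\E_0e^{H(g)-H(g^\circ)}\leq Ce^{CS_x(g^\circ)}$. Now let $\E$ refer to the Gibbs measure with boundary conditions $\mathsf a,\mathsf b$.
By Jensen's inequality and \eqref{E:moment},
\begin{equation}\label{E:upper}
\frac{T_x(\mathsf a,\mathsf b)}{T^4(\mathsf a,\mathsf b)}\geq c\,\E\biggl\{\frac1{\E_0e^{H(g)-H(g^\circ)}}\biggr\}
 \geq c\exp\bigl\{-C\,\E S_x(g)\bigr\}.
\end{equation}

It remains to bound $S_x$ for most $x$. The main term in \eqref{E:dH stress} pairs $W$ with the function
$(x',t)\mapsto t^{-2}\int\tau_k(x)\psi'(\frac{x-x'}t)\,dx$. Computing its $H^2$ norm on the unit square, we get
$$
2^j\|\partial_QH\|^2\leq C\sum_i\int_{2^j}^{2^{j+2}}\!\!\int_{Q^+}|\tau_k*\psi^i_t(x')|^2\,\frac{dx'\,dt}t+C2^{3j/4}.
$$
Here $\psi^i_t=t^{-1}\psi^i(\cdot/t)$, and the $\psi^i$ are finitely many test functions of mean zero. By Plancherel,
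$\iint|\tau*\psi_t^i|^2\,dx'\,dt/t\leq C\|\tau\|_{L^2}^2$. Apply this to the restriction of the bounded function $\tau_k$ to the five slabs.
It shows that the average of $S_x(g)$ over the middle slab is at most $C$, for every $g$.

By \eqref{E:upper}, therefore, $T^4(\mathsf a,\mathsf b)\leq CT_x(\mathsf a,\mathsf b)$ for three quarters of all $x$. Choose an $x$ for
which this holds for both $(\mathsf a,\mathsf b)$ and $(\mathsf a',\mathsf b')$. Since $T_x$ is a product, \eqref{E:lower} now gives
\eqref{E:cross}.
\end{proof}

Let $\Pi_j$ denote averaging over dyadic intervals of length $2^j$, and let $\langle\cdot\rangle_J$ denote the average over $J$.

\begin{lemma}\label{L:scale}
For each large $d$ there is a constant $C_d$ with the following property. For every $k_0\geq C_d$ there are $k\in[k_0,k_0+C_d]$ and a
constant $\bar\tau=O(1)$ so that for each slab $J$,
$$
\E_{\nu_k}\bigl\langle|\Pi_{k-d}\tau_k-\bar\tau|^2\bigr\rangle_J\leq C2^{-d}.
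$$
\end{lemma}

\begin{proof}
Let $\varepsilon>0$, and consider the levels $k=k_0+2di$ with $1\leq i\leq1/\varepsilon$. The operators $\Pi_{k-d}-\Pi_{k+d}$ are mutually
orthogonal projections. Fix $k'$ much larger than all these $k$. As $\tau_{k'}$ is bounded, there is one such $k$ and a dyadic interval $J$
of length $2^{k+d}$ for which $\E_{\nu_{k'}}\langle|(\Pi_{k-d}-\Pi_{k+d})\tau_{k'}|^2\rangle_J\leq C\varepsilon$. By
Proposition~\ref{P:F}(ii), $|\tau_{k'}-\tau_k|\leq C2^{-k/4}$. So for $k_0$ large,
$$
\E_{\nu_{k'}}\zeta\leq C\varepsilon\qtq{where}\zeta=\bigl\langle|(\Pi_{k-d}-\Pi_{k+d})\tau_k|^2\bigr\rangle_J .
$$

We transfer this to $\nu_k$. Let $J'$ be $J$ enlarged by a large fixed number of slabs on each side. Under $\nu_{k'}$, condition on all
variables except those in $J'$ of level below $k$. By Proposition~\ref{P:F}(i), the resulting exponent differs from that of $\nu_k$, with
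the same boundary condition, by at most
$$
C_d\Bigl(1+\sum_{j\geq k}2^k\|g_j\|_{J''}\Bigr),
$$
where $J''$ is $J'$ with one more slab on each side. By \eqref{E:moment}, this is $O_d(1)$ with probability at least $\frac12$. By
Lemma~\ref{L:mixing}, the conditional expectation of $\zeta$ under $\nu_k$ is at least $\frac12\E_{\nu_k}\zeta$ for every boundary condition.
Hence $\E_{\nu_k}\zeta\leq C_d\E_{\nu_{k'}}\zeta$, where $C_d$ does not depend on $\varepsilon$. Choose $\varepsilon$ to make this at most
$2^{-d}$.

By Lemma~\ref{L:mixing} again, $\langle\tau_k\rangle_J$ has variance $O(2^{-d})$ under $\nu_k$. Let $\bar\tau$ be its mean. This proves
the bound for our interval $J$, and by stationarity for each slab.
\end{proof}

We can now expand around $\nu_k$.

\begin{proposition}\label{P:expansion}
There are $\varepsilon>0$ and $C$, independent of $m$, and holomorphic functions $P_m$ on $|z|<\varepsilon$ with $|P_m|\leq C$, so that for
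large $m$ and real $z$,
$$
\lim_{\ell\to\infty}\tfrac1\ell\log\Xi_{\ell,m}(z)=P_m(z).
$$
\end{proposition}

\begin{proof}
We choose parameters in this order: $a$ small, $r$ large, $\eta$ small, $d$ large, $k$ large as in Lemma~\ref{L:scale}, and finally $z$
small. Each is bounded, away from zero and infinity, in terms of the earlier ones. Let $m>k$.

Group the slabs into \emph{blocks} $B$ of $r$ slabs. Let $\omega_B$ consist of a state for the first slab of $B$, drawn from the stationary
law of $\nu_k$, and an independent uniform variable. Take these independent for different $B$. Use the uniform variable to fill in the rest
of $B$ according to its conditional law given the first slabs of $B$ and of the next block $B'$. By Lemma~\ref{L:mixing}, $\nu_k$ is
obtained from this product measure by inserting factors $\exp O(e^{-cr})$, each depending on one pair $(\omega_B,\omega_{B'})$.

We apply Lemma~\ref{L:cluster}. The independent variables are the $\omega_B$, which we regard as having level $k$, and the $G_Q$ of levels
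$k\leq j<m$. Put
$$
Y_Q=c\|G_Q\|^2\qtq{and}Y_B=(\xi_B/\eta)^2,\qtq{where}\xi_B=\bigl\langle|\Pi_{k-d}\tau_k-\bar\tau|\bigr\rangle_B .
$$
The variable $\xi_B$ is bounded, depends on four consecutive $\omega$'s, and has $\E\xi_B^2\leq C2^{-d}$. So the hypotheses on the $Y_v$
hold for $d$ large. We call the contribution of a group of terms to the left side of \eqref{E:load} its \emph{load}. The factors just
inserted have load $O(e^{-cr})$.

What is left of the exponent in $\Xi_{\ell,m}$ is $\sum F_I-H+\sum\log D_Q$. Regard $F=F_I$ as a function of the levels from $k$ upward, and
write
\begin{equation}\label{E:telescope}
F=F(0)+\sum_{j\geq k}\bigl[F(g_j)-F(0)\bigr]+\sum_{j>i\geq k}\Delta_{ij}F,
\end{equation}
where
$$
\Delta_{ij}F=F(g_{<i+1}+g_j)-F(g_{<i+1})-F(g_{<i}+g_j)+F(g_{<i}).
$$
We will repeatedly use the following count: the sum of $e^{-c|I|}$ over those $I$ that involve a given variable of level $l$ is $O_r(2^l)$.

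The terms $F_I(0)$, less the corresponding terms of $H$, have load $O_r(2^k|z|+2^ke^{-c2^k})$.

By Proposition~\ref{P:F}(i), $|\Delta_{ij}F_I|\leq Ce^{-c|I|}\theta_i2^{-j}\max\|G_Q\|$, where the maximum is over the cells of level $j$
that are involved. This term depends only on variables of levels $k,\ldots,i$ and $j$, and on at most $C(1+i-k+2^{-k}|I|)$ of them. Fix $a$
so that $e^{aC}\leq2^{1/8}$. At a variable of level $l$, the load is then
$$
O_r\Bigl(2^l\sum_{j>i\geq l}2^{-i/8}2^{-j}+\sum_{i\geq k}2^{-i/8}\Bigr)=O_r(2^{-k/8}).
$$

By \eqref{E:stress} and Proposition~\ref{P:F}(i),
$$
F_I(g_j)-F_I(0)=\tau_I(g_{<k})\,\phi^\circ[g_j]'(\min I)+O\bigl((|z|+2^{-k/8})e^{-c|I|}\|g_j\|_I\bigr).
$$
The errors have load $O_r(|z|+2^{-k/8})$. At no greater cost we may drop the main terms with $|I|>2^k$ and replace the sum of the others
by $\int\tau_k\,\phi^\circ[g_j]'$. Subtracting $\bar\tau$ from $\tau_k$ changes this integral only by boundary terms. On a block,
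\begin{align*}
\Bigl|\int_B(\tau_k-\bar\tau)\,\phi^\circ[g_j]'\Bigr|&\leq C|B|\,(\xi_B+2^{-d})\,\|g_j\|_B\\
&\leq C_r2^{k-j}(\eta+2^{-d})\bigl(1+Y_B+\max Y_Q\bigr).
\end{align*}
Each such term involves $O_r(1)$ variables, and a cell of level $j$ is involved with $O(2^{j-k})$ blocks. So these terms have load
$O_r(\eta+2^{-d})$.

Lastly, split each $\log D_Q$ as in \eqref{E:telescope}, using those levels from $k$ upward that lie above the level $l$ of $Q$. The bounds
of Proposition~\ref{P:F}(i) hold with $|s|\,\|G_Q\|^2$ in place of $e^{-c|I|}$. If $l<k$, this is $O_k(|s|)$. If $l\geq k$, it is at most
$|s|2^{3l/4}\|G_Q\|$, and $\|G_Q\|\,\|G_{Q'}\|\leq C(Y_Q+Y_{Q'})$. The sum of $2^{3l/4}$ over all cells of levels $l\leq j$ that meet a shadow of
level $j$ is $O(2^j)$. So the same count applies, and all these terms have load $O_{r,k}(|z|)$.

With our order of choices, the total load is below $\varepsilon(a)$, uniformly in $m$ and $\ell$. Keep those terms whose variables all lie in
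$[0,\ell]$. By Lemma~\ref{L:cluster}, the logarithm of the expectation is a holomorphic function bounded by $C\ell$. The system of terms is
periodic and the cluster series converges absolutely, so this logarithm divided by $\ell$ has a bounded holomorphic limit. For real $z$ and
fixed $m$, the omitted boundary terms and the eigenfunctions of $T$ change $\log\Xi_{\ell,m}$ by a bounded amount. We obtain $P_m$ by adding the
logarithm of the leading eigenvalue of $T$, divided by the length of a slab.
\end{proof}

\section{Main Theorem and Applications}

\begin{theorem}\label{T:main}
Let $u_0,\ldots,u_p$ be local functions with $u_0$ stable, and let $\beta_*>0$. The limit
$$
P(\beta,\lambda)=\lim_{n\to\infty}\tfrac1n\log\calZ_n\bigl(\beta,u_0+\lambda_1u_1+\cdots+\lambda_pu_p\bigr)
$$
exists and is real analytic in a neighbourhood of $(\beta_*,0)$.
\end{theorem}

\begin{proof}
By Propositions~\ref{P:F}(iii) and~\ref{P:expansion}, for real $|z|<\varepsilon$ the upper and lower limits of $\frac1n\log\calZ_n$ are both
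within $C2^{-m/4}$ of $p_0(s)+P_m(z)/\rho$. So the limit exists, and $P_m(z)$ converges for real $z$. By Vitali's theorem, the limit extends
holomorphically to $|z|<\varepsilon$. It is even in $s$, and hence is a holomorphic function of $\lambda$ and $s^2=1/\beta-1/\beta_0$.

This proves analyticity for $0<1/\beta-1/\beta_0<\varepsilon^2/4$ and $|\lambda|<\varepsilon/2$. All constants, including the bound on the scale
$k$ in Lemma~\ref{L:scale}, are uniform for $\beta_0$ in a compact set. Hence so is $\varepsilon$, and it suffices to take $\beta_0$ slightly
larger than $\beta_*$.
\end{proof}

No smallness is required of $u_0$. Thus $P$ is analytic at every point of any finite-dimensional family of stable interactions. Since the
directions $u_i$ are arbitrary, the theorem also controls the local statistics.

\begin{corollary}\label{C:local}
Let $u_0$ be stable and let $u=u_0+\sum\lambda_iu_i$. For every local function $v$, the limit of $\E_n^{\beta,u}\{v\}$ exists and is real
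analytic in $(\beta,\lambda)$ near each point $(\beta_*,0)$. For stable $u$ and every $\beta>0$, the particles converge in law to a stationary
point process. Its Laplace functional at any $0\leq f\in C^2_c(\R)$ is real analytic in $\beta$ and in the coupling constants.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{T:main} with $v$ as an extra direction, with coefficient $t$. By rotation invariance, the derivative of $\frac1n\log\calZ_n$ at
$t=0$ is $-\E_n^{\beta,u}\{v\}$. These functions are convex in $t$ and have a differentiable limit, so their derivatives converge to
$\partial_tP$, which is analytic.

The point processes have intensity one and so are tight. The function $v=\exp(-\sum f(x_j))-1$ is local, and the expectations of such functions
determine the law of a point process.
\end{proof}

To deduce Theorem~\ref{T:pair}, let $u_1$ be the local function of the pair potential, and take $u_0=\beta_*u_1$ and
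$\lambda_1=\beta-\beta_*$. Taking $u=0$ instead gives the statement sought in \cite{KR}.

\begin{corollary}
For $0\leq f\in C_c^2(\R)$, the Laplace functional of $\mathrm{Sine}_\beta$ at $f$ is real analytic in $\beta\in(0,\infty)$.
\end{corollary}

Interactions of arbitrary strength also say something about the unperturbed ensemble, because they describe its large deviations.

\begin{corollary}
Let $v\in C_c^2(\R^r)$, and let $V_n$ be the sum of $v$ over all runs of $r$ consecutive spacings of the circular $\beta$-ensemble, scaled to mean
spacing one. Then
$$
\Lambda(\beta,t)=\lim_{n\to\infty}\tfrac1n\log\E_n^{\beta,0}\bigl\{e^{tV_n}\bigr\}
$$
is real analytic on all of $(0,\infty)\times\R$. The variables $V_n/n$ obey a large deviation principle whose rate function is the Legendre
transform of $\Lambda(\beta,\cdot)$. This rate function is not affine on any interval where it is finite.
\end{corollary}

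\begin{proof}
Every real multiple of \eqref{E:spacing} is stable, so Theorem~\ref{T:main} applies at every $t$. The large deviation principle follows from the
G\"artner--Ellis theorem. An affine piece of the rate function would produce a corner in $\Lambda$.
\end{proof}

\end{document}
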